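\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title{\bf Subexponential growth of elliptic periodic points for almost every area-preserving map of the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}\quad The number of elliptic periodic points of an area-preserving map can grow arbitrarily fast with the period, and it does so on residual subsets of some open sets of maps. We prove that this growth is subexponential for almost every smooth Gaussian perturbation of an arbitrary analytic area-preserving diffeomorphism of $\T^2$, such as the standard map. More precisely, the sum of the inverse unstable multipliers over all points of period $p$ is almost surely at most $e^{o(p)}$. This is the upper bound predicted, on the exponential scale, by the Hannay--Ozorio de Almeida sum rule, and we obtain it with no hyperbolicity assumption. It also answers Bowen's question on periodic points and topological entropy for these maps.

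\tableofcontents

\section{Introduction}
\quad Stable and unstable motions are interwoven in a conservative system, and little is known about their proportions. Let $f$ be an area- and orientation-preserving diffeomorphism of $\T^2=\R^2/\Z^2$. For $x\in\Fix(f^p)$, denote by $\mu_p(x)\ge1$ the spectral radius of $Df^p(x)$. The point $x$ is \textbf{hyperbolic} if $\mu_p(x)>1$, and \textbf{elliptic} if $|\tr Df^p(x)|<2$. Nondegenerate elliptic points are the centers of islands of stability. We address the following problem:
\begin{quote}
\emph{How many elliptic points of period $p$ does a typical area-preserving map have?}
\end{quote}
If typical is understood in the sense of Baire, there is no upper bound at all \cite{GTS}. Arnold proposed to study the growth of periodic points for almost every map instead, and asked for an exponential bound \cite[Problem 1992-13]{Ar}. We show that for elliptic points the almost sure exponential rate is zero, however large the entropy is (Corollary \ref{cor:elliptic}).

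This is a case of a more general estimate. The \textbf{sum rule} of Hannay and Ozorio de Almeida \cite{HO}, a basic input of semiclassical theory, says that the periodic points of a chaotic map, weighted by their inverse multipliers, have total weight close to one. It holds for Anosov maps. In the presence of homoclinic tangencies, the expansion gained along one part of an orbit can be lost along another, so the weights can be exponentially larger than the local hyperbolicity suggests. We prove that nevertheless, almost surely,
\[
\sum_{x\in\Fix(f^p)}\frac1{\mu_p(x)}\le e^{o(p)}
\]
(Theorem \ref{thm:sum}). As a consequence, the growth rate of all periodic points equals the topological entropy whenever the latter is positive (Corollary \ref{cor:bowen}). Bowen asked whether this equality is typical \cite{Bo}.

The results apply to random perturbations of the standard map
\begin{equation}\label{standard}
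F(x_1,x_2)=(2x_1-x_2+L\sin2\pi x_1,\ x_1)
\end{equation}
for every value of $L$.

The proof compares the number of possible itineraries with the probability that a given itinerary is followed by an orbit with a small multiplier. The difficulty is recurrence. An orbit may retrace long pieces of itself, so that many tangencies depend on the same random variables, and the effects of these variables at different visits may cancel. We view the derivative cocycle as a path in a tree and erase its backtracking at unit speed. This puts the tangencies in an order in which their dependence on the perturbation is triangular. We then show that every piece of orbit that is new, and whose expansion is later lost, costs at least as much in probability as it contributes to the number of itineraries. Repeated pieces contribute nothing to that number.

\textbf{Relation to existing results}. Artin and Mazur \cite{AM} proved that exponential growth of isolated periodic points holds for a dense set of maps. Kaloshin \cite{Ka} showed that arbitrarily fast growth is locally generic. Conservative versions are due to Gonchenko, Turaev and Shilnikov \cite{GTS} and Asaoka \cite{As}, and fast growth can even be typical in generic finite-parameter families \cite{As,Be,Ty}.

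Closest to this paper is the work of Kaloshin and Hunt \cite{KH}. Working without a conservation law, they obtained the bound $\exp(Cp^{1+\delta})$ on the number of periodic points of a prevalent map. Section \ref{sec:nondeg} uses their idea of perturbing an orbit by interpolation polynomials and controlling products of distances. Gorodetski and Kaloshin \cite{GK} proved that near a homoclinic tangency there are typically finitely many sinks making a bounded number of passes through the tangency region. We impose no restriction on the orbits.

For $C^\infty$ surface diffeomorphisms, Burguet \cite{Bu} determined the growth rate of the saddles whose exponents are bounded away from zero. Liao and Tong \cite{LT1,LT2} recently obtained precise asymptotics for saddles, and an entropy gap for sinks and sources. These results do not cover elliptic or weakly hyperbolic points. For the standard map with large $L$, elliptic islands are abundant for residual parameters \cite{Du}, and positivity of the metric entropy was proved recently \cite{OA}. Our smooth tools are Yomdin's \cite{Yo,YC}. The counting of itineraries combines the argument behind Ruelle's inequality \cite{Ru} with the Lempel--Ziv device of pointing to a previous occurrence \cite{ZL}.

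The statements are in Section \ref{sec:results}. Section \ref{sec:folds} contains the main deterministic estimate, which concerns a single orbit. Section \ref{sec:count} counts separated periodic orbits, Section \ref{sec:nondeg} bounds their degeneracy, and Section \ref{sec:sum} combines the two.

\section{Results and discussions}\label{sec:results}
\quad Let $F$ be a $C^\infty$ area- and orientation-preserving diffeomorphism of $\T^2$. We write $|x-y|$ for the distance in $\T^2$. Let $J$ be the rotation by $-\pi/2$, and put
\[
\mathcal U=\{h\in C^\infty(\T^2,\R):\|D^2h\|_\infty\le\tfrac12\},\qquad \pi_\pm(z)=z\pm\tfrac12J\nabla h(z).
\]
Whenever $\|D^2h\|_\infty\le1$, the maps $\pi_\pm$ are diffeomorphisms with the same Jacobian $1+\frac14\det D^2h$. Hence
\[
f_h=F\circ\pi_+\circ\pi_-^{-1}
\]
preserves area. This is the usual perturbation of $F$ by a generating function.

Fix $a>0$ and $\beta>1$. Let $\{e_k\}_{k\in\Z^2}$ be the real trigonometric basis of $L^2(\T^2)$, and let $\zeta_k$ be independent standard Gaussian variables. The \textbf{random generating function} is
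\[
h=\sum_{k\in\Z^2}a_k\zeta_ke_k,\qquad a_k=a\exp\big(-\log^\beta(2+|k|)\big).
\]
It is almost surely $C^\infty$. The probability of $\mathcal U$ is positive and tends to $1$ as $a\to0$.

Call a set \textbf{$p$-separated} if any two of its points satisfy $\max_{0\le j<p}|f_h^jx-f_h^jy|\ge1/p$. Let $N_p(h,\lambda)$ be the largest cardinality of a $p$-separated subset of $\{x\in\Fix(f_h^p):\mu_p(x)\le e^\lambda\}$.

\begin{thm}[\textbf{Separated orbits}]\label{thm:sep}
For almost every $h\in\mathcal U$ and every $\theta>0$, if $p$ is large enough, then
\[
N_p(h,\lambda)\le e^{\lambda+\theta p}\qquad\text{for all }\lambda\ge0.
\]
\end{thm}

\begin{thm}[\textbf{Nondegeneracy}]\label{thm:nondeg}
There is an absolute integer $\alpha$ such that the following holds for almost every $h\in\mathcal U$. Each set $\Fix(f_h^p)$ is finite, and for large $p$ every point $x$ of minimal period $p$ satisfies
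\[
|\det(Df_h^p(x)-I)|\ge\exp(-p^{\alpha+3}).
\]
\end{thm}

\begin{thm}[\textbf{Upper bound in the sum rule}]\label{thm:sum}
Assume that $F$ is real-analytic and $\beta\ge2\alpha+11$. Then, for almost every $h\in\mathcal U$,
\[
\limsup_{p\to\infty}\frac1p\log\sum_{x\in\Fix(f_h^p)}\frac1{\mu_p(x)}\le0.
\]
\end{thm}

\begin{cor}[\textbf{Elliptic points}]\label{cor:elliptic}
Under the assumptions of Theorem \ref{thm:sum}, for almost every $h\in\mathcal U$ and every $\chi\ge0$,
\[
\#\{x\in\Fix(f_h^p):\mu_p(x)\le e^{\chi p}\}\le e^{\chi p+o(p)}.
\]
In particular, $f_h$ has at most $e^{o(p)}$ elliptic points of period $p$.
\end{cor}

\begin{cor}[\textbf{Bowen's equality}]\label{cor:bowen}
Under the same assumptions, for almost every $h\in\mathcal U$ such that $h_{\rm top}(f_h)>0$,
\[
\limsup_{p\to\infty}\frac1p\log\#\Fix(f_h^p)=h_{\rm top}(f_h).
\]
\end{cor}

\begin{rem}
The rate in Theorem \ref{thm:sum} is sharp, since the sum tends to $1$ when $f_h$ is Anosov. We do not quantify the term $o(p)$. In particular, we do not decide whether a typical perturbation of \eqref{standard} with large $L$ has any islands. The perturbations are $C^\infty$ but not analytic.
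\end{rem}

\textbf{Conventions}. It suffices to prove each statement on the convex set
\[
\Omega=\{h\in\mathcal U:|\zeta_k|\le R(1+|k|)\text{ for all }k\}
\]
for a fixed $R$, since these sets exhaust $\mathcal U$ up to a null set. The set $\Omega$ is bounded in $C^\infty$. So is the unit ball of the Cameron--Martin space $\HH$, which has orthonormal basis $\{a_ke_k\}$. Fix $\Lambda\ge10$ such that, for $h\in\Omega$ and $j\ge1$, the derivatives of orders $1$ to $3$ of $(x,h)\mapsto f_h^{\pm j}(x)$, in $x$ and along unit vectors of $\HH$, are at most $e^{\Lambda j}$. Unless stated otherwise, $C$ and the constants in $O(\cdot)$ depend only on $F,a,\beta,R$. The period $p$ is always large in terms of all other parameters. The events below are projections of Borel sets, hence measurable for the completed measure.

For an orbit $x_j=f_h^j(x)$ we put $z_j=\pi_-^{-1}(x_j)$ and $A_j=Df_h(x_j)\in SL_2(\R)$. If $x$ is varied arbitrarily and $h$ is varied in the direction $\varphi$, the variation $u_j$ of $x_j$ satisfies
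\begin{equation}\label{var}
u_{j+1}=A_j\big(u_j+Q_j\nabla\varphi(z_j)\big),\qquad Q_j=D\pi_+(z_j)^{-1}J.
\end{equation}
The matrices $Q_j^{\pm1}$ are bounded, and are Lipschitz functions of $z_j$.

\section{Folds of the derivative cocycle}\label{sec:folds}
\quad This section is deterministic. We first describe the backtracking of a path in a tree, and then apply the description to a periodic orbit.

\subsection{Paths in trees}
\quad Let $\gamma:[0,S]\to\mathcal T$ be a unit-speed path in a metric tree $(\mathcal T,d_{\mathcal T})$, made of at most $k$ geodesic segments. The parameters of their endpoints are called breakpoints. A \textbf{fold of depth} $P>0$ is a triple $a<t<b$, with $t$ a breakpoint, such that
\[
d_{\mathcal T}(\gamma(a),\gamma(t))=d_{\mathcal T}(\gamma(t),\gamma(b))=\diam\gamma([a,b])=2P.
\]
Its \textbf{height function} is
\[
H(s)=\begin{cases}d_{\mathcal T}(\gamma(s),\gamma(a))-P,&a\le s\le t,\\ d_{\mathcal T}(\gamma(s),\gamma(b))-P,&t\le s\le b.\end{cases}
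\]
Note that $H\le P$.

\begin{lem}\label{lem:tree}
There are folds $(a_i,t_i,b_i)$, $1\le i\le N\le2k+2$, with depths $P_i$ and height functions $H_i$, and closed intervals $Z_i^-\subset[a_i,t_i]$, $Z_i^+\subset[t_i,b_i]$, called arms, with the following properties. Write $Z_i=Z_i^-\cup Z_i^+$.
\begin{itemize}
\item[(a)] No breakpoint is interior to an arm. The set $\gamma(Z_i^-)$ lies on the geodesic $[\gamma(a_i),\gamma(t_i)]$, and $\gamma(Z_i^+)$ lies on $[\gamma(t_i),\gamma(b_i)]$. Moreover $H_i(s)=s-\min Z_i^-$ on $Z_i^-$, and $H_i(s)=\max Z_i^+-s$ on $Z_i^+$.
\item[(b)] $H_i\le0$ on $[a_i,b_i]\setminus(Z_1\cup\dots\cup Z_i)$.
\item[(c)] The arms have disjoint interiors, and $Z_\infty=[0,S]\setminus\bigcup_iZ_i$ has measure at most $\diam\gamma([0,S])$.
\end{itemize}
\end{lem}

\begin{proof}
We erase $[0,S]$ continuously, using $P\ge0$ as a clock. The erased set is always a finite union of disjoint closed intervals, and at $P=0$ it is the set of breakpoints. The erased intervals containing $0$ and $S$ are called \emph{ends}, and the others \emph{loops}. The path $\gamma$ will take the same value at the two endpoints of a loop, and this value is its \emph{base}. The base of an end is the image of its inner endpoint. The complementary intervals are called \emph{gaps}, and $\gamma$ is geodesic on each of them.

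A loop is \emph{active} if the two adjacent gaps leave its base in the same direction, and \emph{dormant} otherwise. Ends are always active. Active intervals grow at unit speed into each adjacent gap, and dormant loops stay fixed. Intervals that meet are replaced by their union. At most $2k+2$ loops are ever created. Each is active during a single, possibly empty, period of time, its \emph{run}. We number the nonempty runs in the order in which they finish, and let $Z_i^\mp$ be the intervals erased on the left and on the right during the $i$th run.

Call a loop \emph{old} if it is dormant now, or was dormant when it was absorbed. We claim that at time $P$:
\begin{itemize}
\item[(i)] every erased interval and every old loop is mapped into the closed ball of radius $P$ about its base;
\item[(ii)] if $G$ is a gap adjacent to an active interval $I$, there is a breakpoint $t\in I$ such that $\gamma$, followed from the far endpoint of $G$ to $t$ with some old loops skipped, is a geodesic of length $|G|+P$.
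\end{itemize}
Both hold at $P=0$ and persist while the intervals grow. Intervals that merge have the same base, so (i) survives a merger. For (ii), just before the merger walk from $G$ across dormant loops and vanishing gaps to the first active interval that takes part in it. With the dormant loops skipped, this walk is geodesic. Continue it by the geodesic that (ii) provides for that active interval. The two overlap along a gap, so their union is geodesic. This proves the claim.

Now take a time $P$ in the interior of the $i$th run, at which no interval merges or changes status. Let $I$ be the loop and $o$ its base. By (ii) there is a breakpoint $t\in I$, fixed during the run, with $d_{\mathcal T}(o,\gamma(t))=P$. The point $\gamma(t)$ does not lie in the direction in which the two gaps leave $o$, and the parts of the arms erased so far are mapped into $[o,\gamma(t)]$.

Walk from $I$ to the right, up to the next active interval, and continue by (ii). With old loops skipped, this walk is a geodesic $\Gamma$ from $o$ of length greater than $P$. The skipped loops are based on $\Gamma\setminus\{o\}$. Let $b$ be the first parameter after $I$ with $d_{\mathcal T}(o,\gamma(b))=P$. Let $o'$ be the base of the skipped loop containing $b$, or $o'=\gamma(b)$ if there is none. By (i), $d_{\mathcal T}(o',\gamma(b))\le P$. Since $o'\ne o$, this forces $\gamma(b)$ to lie in the direction of $\Gamma$ from $o$. Hence $d_{\mathcal T}(\gamma(t),\gamma(b))=2P$. By convexity, all points of $[o,o']$ are within $P$ of $\gamma(b)$.

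Define $a$ in the same way on the left. The set $\gamma([a,b])$ lies in the ball of radius $P$ about $o$, so $(a,t,b)$ is a fold. Its height can be positive only on $I$ and on nondegenerate old loops, and these are contained in $Z_1\cup\dots\cup Z_i$. Letting $P$ increase to the end of the run, along a sequence for which $a$ and $b$ converge, we obtain (a) and (b).

If the process stops at time $P_*$, the two ends have erased a set of measure $2P_*$, and this is the measure of $Z_\infty$. For $P<P_*$, apply (ii) to the left end and to the next active interval. This gives a geodesic of length greater than $2P$ between two points of $\gamma$, and (c) follows.
\end{proof}

\subsection{The estimate for a periodic orbit}\label{sub:setting}
\quad Fix a small $\theta>0$ and put
\[
n=\lceil\theta^{-1}\rceil,\qquad M=\lceil\theta^{-2}\rceil,\qquad \vartheta=\frac{\theta}{nM^22^M},\qquad D=\Big\lceil\frac{3\Lambda}{\theta^2\vartheta}\Big\rceil.
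\]
An integer $k$ is \textbf{admissible} if $k=D^i$ with $0\le i\le2\Lambda/(\theta^3\vartheta)$. Given $k$, the integers $\lfloor ip/k\rfloor$ cut the time axis into \textbf{long blocks}, and the integers $\lfloor ip/(Dk)\rfloor$ cut it into \textbf{short blocks}. Set
\[
m=\lceil p/(Dk)\rceil,\qquad w=\lfloor\vartheta p/k\rfloor,\qquad E=\theta^2w.
\]
These three numbers are proportional to $p$, so any power of $p$ is eventually smaller than $e^E$. They satisfy
\begin{equation}\label{scales}
\Lambda m\le E,\qquad m\,p/w\le\theta p,\qquad nk\,M^22^Mw\le\theta p.
\end{equation}

Let $\rho=\exp(-\log^2p)$. Given $x\in\Fix(f_h^p)$, we call the integers \textbf{sites}, and join two sites $i,j$ if $|z_i-z_j|\le2\rho$. The connected components are the \textbf{clusters}. They are $p$-periodic sets, and the points $z_j$ of one cluster form a set of diameter at most $2p\rho$. A cluster is \textbf{crowded} if it contains more than $M$ residues modulo $p$.

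Fix a Gevrey function $\omega$ of order $2$, supported in the unit disc and equal to $1$ on the disc of radius $1/2$. Fix also a $\rho/4$-dense grid with at most $C\rho^{-2}$ points. Let $\mathcal V$ be the family of spaces spanned by the functions
\[
\omega\big((z-c)/\rho\big)\,(z-c)^\nu,\qquad |\nu|\le2M+1,
\]
where $c$ ranges over a set of at most $2nk+2$ grid points. The Fourier coefficients of these functions at frequency $\xi$ are at most $C_M\exp(-c_0(\rho|\xi|)^{1/2})$. Splitting the frequencies at $\rho^{-2}$ shows that their norms in $\HH$ are at most $\exp(C\log^{2\beta}p)=e^{o(p)}$. We give each $V\in\mathcal V$ the norm of $\HH$. Note that
\[
\#\mathcal V=e^{o(p)},\qquad \dim V\le Cp/w,
\]
and that $p/w$ is bounded in terms of $\theta$.

Finally, put $d(i,j)=\log\|Df_h^{j-i}(x_i)\|$. For a periodic set of sites $U$, let $\len U$ be the sum of $d(i,j)$ over the short blocks $[i,j]$ of one period that meet $U$. We call $U$ a \textbf{skeleton} if, modulo $p$, it is a union of at most $Cp/w$ intervals, and it meets every cluster that is not crowded.

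\begin{pro}\label{pro:main}
Let $h\in\Omega$, $x\in\Fix(f_h^p)$ and $\mu_p(x)\le e^\lambda$. There are an admissible $k$, a space $V\in\mathcal V$ and an integer $K\in[0,2n\Lambda p]$ such that:
\begin{itemize}
\item[(a)] there is a skeleton $U$ with $\len U\le K+\lambda+C\theta p$;
\item[(b)] there are linear forms $\mathcal L_1,\dots,\mathcal L_s$ on $V$, $s\ge0$, with
\[
\|\mathcal L_1\wedge\dots\wedge\mathcal L_s\|\ge e^{K-C\theta p},
\]
such that $|\mathcal L_i(\varphi)|\le\max_{0\le j\le np}|u_j|$ for every $\varphi\in V$ and every solution $u$ of \eqref{var}.
\end{itemize}
\end{pro}

Part (a) will bound the number of itineraries by about $e^{K+\lambda}$. Part (b) will bound the probability of each by about $e^{-K}$.

\subsection{Proof of Proposition \ref{pro:main}}

\quad\textbf{Step 1: the choice of $k$.} The function $d$ is a pseudometric with $d(i,j)\le\Lambda|i-j|$. Its sum over the long blocks of one period lies in $[0,\Lambda p]$ and is nondecreasing along $k=D^i$. So there is an admissible $k$ for which passing to short blocks increases this sum by at most $\theta^3\vartheta p/2\le\theta kE$.

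Call a long block \emph{regular} if the increase on that block is at most $E$. At most $\theta k$ blocks per period are irregular. Let $l$ be the function on $\Z$ that is affine on each short block $[i,j]$ and increases there by $d(i,j)$. Always $d(i,j)\le l(j)-l(i)+2\Lambda m$ for $i\le j$. Applying this also to the two complementary pieces of a regular block gives
\begin{equation}\label{additive}
|d(i,j)-(l(j)-l(i))|\le5E\qquad\text{for }i\le j\text{ in the same regular block}.
\end{equation}

A site is \emph{exceptional} if it lies in an irregular block, or within $w$ of an endpoint of a long block, or in an interval $[i,i+w]$ contained in a regular block with $d(i,i+w)\le\theta w$. In one period, the sites of the last kind are covered by $Cp/w$ such intervals, and $l$ increases by at most $\theta w+5E$ on each. So the exceptional set $U_0$ consists of at most $Cp/w$ intervals per period, and $\len U_0\le C\theta p$. If $j$ is not exceptional, then $[j-w,j+w]$ lies in a regular block and
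\begin{equation}\label{fast}
d(j-w,j)>\theta w,\qquad d(j,j+w)>\theta w.
\end{equation}
We take $\theta$ so small that the terms $CE$ below are much smaller than $\theta w$.

\medskip
\textbf{Step 2: the tree.} The norms $|Df_h^j(x)\,\cdot|$ are points of the hyperbolic plane, and $d$ is half the hyperbolic distance between them. By Gromov's approximation lemma \cite[Chapter 2, Theorem 12]{GH}, any $q$ points of the hyperbolic plane can be mapped into a metric tree with additive distortion $O(\log q)$. Thus there are points $y_0,\dots,y_{np}$ of a tree with $d_{\mathcal T}(y_i,y_j)=d(i,j)+O(\log p)$.

Let $\gamma:[0,S]\to\mathcal T$ be the piecewise geodesic path through the points $y_j$, where $j$ runs over the endpoints of long blocks. For such $j$, let $s(j)$ be the corresponding parameter. Extend $s$ to a nondecreasing function on $[0,np]\cap\Z$, affine in $l$ on every long block on which $l$ is not constant. By \eqref{additive}, for $i\le j$ in a regular block,
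\begin{equation}\label{track}
s(j)-s(i)=d(i,j)+O(E),\qquad d_{\mathcal T}(y_j,\gamma(s(j)))\le CE.
\end{equation}
Lemma \ref{lem:tree} gives $N\le2nk+2$ folds of $\gamma$. The Cayley--Hamilton theorem gives $\|A^q\|\le2qe^{q\lambda}\|A\|$ for $A=Df_h^p(x)$, so $\diam\gamma\le n\lambda+Cp$. Hence one of the $n$ periods $[ip,(i+1)p]$, which we call the \emph{reference period}, has a parameter range that meets $Z_\infty$ in measure at most $\lambda+C\theta p$.

\medskip
\textbf{Step 3: the skeleton.} We begin with $U=U_0$ and enlarge it, always keeping it periodic. At any stage, a cluster is \emph{free} if it is not crowded and does not meet $U$.

For $i=1,\dots,N$ in turn, consider the sites $j\in[0,np]$ that belong to free clusters and satisfy $s(j)\in Z_i$. If there are none, put $\kappa_i=0$. Otherwise let $\kappa_i$ be the largest value of $H_i(s(j))$ among them, attained at $j_i$, and add to $U$ all sites with $s(j)\in Z_i$ and $H_i(s(j))\le\kappa_i$. After this, no site with $s(j)\in Z_i$ is in a free cluster. At the end, add the sites of the reference period with $s(j)\in Z_\infty$.

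No free cluster remains, because every cluster meets the reference period. The added sites correspond to $O(nk)$ parameter intervals, each inside one long block. By Lemma \ref{lem:tree}(a), their total length is at most $2\sum\kappa_i+\lambda+C\theta p$. Put
\[
K=\Big\lceil2\sum_i\kappa_i\Big\rceil\le S+1\le 2n\Lambda p.
\]
The irregular blocks were already in $U_0$, so \eqref{scales}, \eqref{additive} and \eqref{track} give part (a).

Call the $i$th fold \emph{deep} if $\kappa_i\ge3\Lambda w$. The other folds contribute at most $C\theta p$ to $K$. For a deep fold, let $\mathcal C_i$ be the cluster of $j_i$. It was free at stage $i$, and therefore:
\begin{itemize}
\item $\mathcal C_i$ has at most $M$ residues and contains no exceptional site;
\item no site $j\in\mathcal C_i\cap[0,np]$ has $s(j)\in Z_1\cup\dots\cup Z_{i-1}$;
\item the sites of $\mathcal C_i$ with $s(j)\in Z_i$ have height at most $\kappa_i$.
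\end{itemize}
Choose a grid point $c_i$ within $\rho/4$ of $z_{j_i}$, and let $V\in\mathcal V$ be the space defined by these points.

\medskip
\textbf{Step 4: the linear form of a fold.} Fix a deep fold $(a,t,b)$ of depth $P\ge3\Lambda w$, and omit its index. Let $t'$ be an endpoint of a long block with $s(t')=t$. In a tree, the broken line through consecutive points $y_j$ of a block contains the geodesic between its endpoints. So there are sites $a'<t'<b'$, in the long blocks corresponding to $a$ and $b$, with $y_{a'}$ and $y_{b'}$ within $E$ of $\gamma(a)$ and $\gamma(b)$.

Consider sequences of row vectors satisfying $\xi_j=\xi_{j+1}A_j$. Choose two of them, $\xi^-$ and $\xi^+$, with
\[
|\xi^-_{a'}|=|\xi^+_{b'}|=1,\qquad|\xi^-_{t'}|=e^{d(a',t')},\qquad|\xi^+_{t'}|=e^{d(t',b')}.
\]
The last two norms are $e^{2P+O(E)}$. The determinant of $\xi_j^-,\xi_j^+$ does not depend on $j$, and at $j=b'$ its modulus is at most $e^{d(a',b')}\le e^{2P+CE}$. After multiplying $\xi^-$ by a scalar of modulus $e^{O(E)}$, we may therefore assume $|\xi^+_{t'}-\xi^-_{t'}|\le e^{CE}$.

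Put $\eta_j=e^{-P}\xi_j^-$ for $a'\le j<t'$, and $\eta_j=e^{-P}\xi_j^+$ for $t'\le j<b'$. Define
\[
\mathcal K(\varphi)=\sum_{a'\le j<b'}\eta_jQ_j\nabla\varphi(z_j).
\]
By \eqref{var}, $\xi_{j+1}u_{j+1}-\xi_ju_j=\xi_jQ_j\nabla\varphi(z_j)$. Summing over the two halves gives
\begin{equation}\label{boundary}
e^P|\mathcal K(\varphi)|\le e^{CE}\max_{0\le j\le np}|u_j|.
\end{equation}

For a nonexceptional site $j\in[a',b')$ with $s(j)\in[a,b]$, we have
\begin{equation}\label{coeff}
|\eta_j|\le e^{H(s(j))+CE},\qquad\text{and}\qquad|\eta_j|\ge e^{H(s(j))-CE}\ \text{ if }s(j)\in Z^-\cup Z^+.
\end{equation}
On the right half, these follow from $e^{d(t',b')-d(t',j)}\le|\xi^+_j|\le e^{d(j,b')}$, from \eqref{track} and from Lemma \ref{lem:tree}(a). The left half is symmetric. If instead $s(j)\notin[a,b]$, then $j$ shares a regular block with $a'$ or $b'$ and is at $d$-distance $O(E)$ from it, so $|\eta_j|\le1$.

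Functions in $V$ vanish near every $z_j$ with $j\notin\bigcup_i\mathcal C_i$, and $H\le P$. Restoring the index, we obtain
\begin{equation}\label{norm}
\|\mathcal K_i\|_{V^*}\le e^{P_i+CE}.
\end{equation}

\medskip
\textbf{Step 5: test functions.} For each deep fold $i$ we construct $\varphi_i\in V$ with
\begin{equation}\label{test}
\|\varphi_i\|_\HH\le e^{CM^22^Mw},\qquad|\mathcal K_i(\varphi_i)|\ge e^{\kappa_i-CE},\qquad|\mathcal K_{i'}(\varphi_i)|\le e^{CE}\ \text{ for deep }i'<i.
\end{equation}
Write $z_*=z_{j_i}$. Since $\mathcal C_i$ has at most $M$ residues, there is $\ell=2^q\Lambda Mw$, with $0\le q\le M$, such that no distance $|z_j-z_*|$ lies in $(e^{-2\ell},e^{-\ell}]$. Call a site of $\mathcal C_i$ \emph{near} if $|z_j-z_*|\le e^{-2\ell}$, and \emph{far} otherwise. For a unit vector $v$, set
\[
\varphi_i(z)=\omega\Big(\frac{z-c_i}\rho\Big)\langle v,z-z_*\rangle\prod_{j\text{ far, modulo }p}\frac{|z-z_j|^2}{|z_*-z_j|^2}.
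\]
Then $\|\varphi_i\|_\HH\le e^{2M\ell+o(p)}$. At near sites $\nabla\varphi_i(z_j)=v+O(Me^{-\ell})$, and at all other sites $\nabla\varphi_i(z_j)=0$. By Lemma \ref{lem:tree}(b) and Step 3, the sites of $\mathcal C_i$ have nonpositive height in every earlier fold. With \eqref{coeff}, this gives the first and third bounds in \eqref{test}.

In the $i$th fold, all near sites satisfy $|\eta_j|\le e^{\kappa_i+CE}$. So the second bound holds for a suitable $v$ as soon as
\begin{equation}\label{nocancel}
\Big|\sum_{j\in[a',b')\text{ near}}\eta_j\Big|\ge e^{\kappa_i-CE}.
\end{equation}

First, two near sites differ by at least $w$. Indeed, if $j$ and $j+q$ are near with $0<q<w$, then consecutive points among $z_j,z_{j+q},\dots,z_{j+Mq}$ are within $Ce^{\Lambda Mw-2\ell}<\rho$. The cluster would then be crowded. By \eqref{fast} and \eqref{track}, the heights of two near sites on the same arm differ by at least $\theta w/2$.

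Let $j^\pm$ be the highest near site on $Z_i^\pm$, if there is one. All other near sites together contribute at most $e^{\kappa_i-\theta w/2+CE}$ to the sum. One of $j^\pm$ has height $\kappa_i$. If the other is absent or has height below $\kappa_i-\theta w/4$, then \eqref{coeff} gives \eqref{nocancel}.

In the remaining case both heights exceed $2\Lambda w$. So $j^++w$ and $j^--w$ are still on the respective arms, and the upper bounds of Step 4 give
\[
|\eta_{j^++w}|\le|\eta_{j^+}|,\qquad|\eta_{j^--w}|\le|\eta_{j^-}|.
\]
Let $\hat\eta^\pm=\eta_{j^\pm}/|\eta_{j^\pm}|$, and let $\psi\in[0,\pi/2]$ be the angle between their lines. Put $\Phi_+=Df_h^w(x_{j^+})$ and $\Phi_-=Df_h^w(x_{j^+-w})$. Both sites are near, so $\|\Phi_--Df_h^w(x_{j^--w})\|\le1$. Hence
\[
|\hat\eta^+\Phi_+^{-1}|\le1,\qquad|\hat\eta^+\Phi_-|\le2+\psi\|\Phi_-\|.
\]
Since $\det\Phi_+=1$, the first inequality says that $|\Phi_+e|\le1$ for a unit vector $e\in\ker\hat\eta^+$. Decomposing the identity along $e$ and $e^\perp$, we get
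\[
\|\Phi_+\Phi_-\|\le\|\Phi_-\|+\|\Phi_+\|\,(2+\psi\|\Phi_-\|).
\]
By \eqref{additive} the left side is at least $e^{-15E}\|\Phi_+\|\|\Phi_-\|$, and by \eqref{fast} $\|\Phi_\pm\|\ge e^{\theta w}$. Thus $\psi\ge e^{-16E}$, so $|\eta_{j^+}+\eta_{j^-}|\ge e^{\kappa_i-CE}$. This proves \eqref{nocancel}.

\medskip
\textbf{Step 6: the determinant.} Renumber the deep folds consecutively, and consider the quadratic forms $G_i(\varphi)=\|\varphi\|_\HH^2+\sum_{i'\le i}\mathcal K_{i'}(\varphi)^2$ on $V$. By the formula for a rank-one perturbation and by \eqref{test},
\[
\frac{\det G_i}{\det G_{i-1}}\ge\frac{\mathcal K_i(\varphi_i)^2}{G_{i-1}(\varphi_i)}\ge e^{2\kappa_i-CM^22^Mw}.
\]
Multiply these inequalities and use \eqref{scales} and the Cauchy--Binet formula. This gives
\[
\sum_{\mathcal S}\Big\|\bigwedge_{i\in\mathcal S}\mathcal K_i\Big\|^2\ge e^{K-C\theta p},
\]
where $\mathcal S$ runs over the sets of deep folds. The number of terms is bounded independently of $p$, so one term satisfies the same bound with a larger $C$. For that $\mathcal S$, \eqref{norm} and Hadamard's inequality give $\prod_{i\in\mathcal S}e^{P_i}\ge e^{-C\theta p}\|\bigwedge_{i\in\mathcal S}\mathcal K_i\|$. Therefore
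\[
\Big\|\bigwedge_{i\in\mathcal S}e^{P_i}\mathcal K_i\Big\|\ge e^{-C\theta p}\Big\|\bigwedge_{i\in\mathcal S}\mathcal K_i\Big\|^2\ge e^{K-C\theta p}.
\]
By \eqref{boundary}, the forms $e^{P_i-CE}\mathcal K_i$, $i\in\mathcal S$, satisfy part (b). \qed

\section{Counting separated orbits}\label{sec:count}

\subsection{Smooth preliminaries}
\quad We use the following form of Yomdin's reparametrization theorem.

\begin{thm}[\cite{Yo,Gr,Bz}]\label{thm:yomdin}
Let $\mathcal B$ be a $C^\infty$-bounded set of self-maps of $\T^d$, and let $r\ge1$ and $\delta>0$. There are $\varepsilon,C_*>0$ with the following property. For all $T\in\mathcal B$, $y\in\T^d$ and $q\ge1$, the Bowen ball
\[
\{y':|T^jy'-T^jy|\le\varepsilon\text{ for }0\le j\le q\}
\]
is covered by the images of at most $C_*e^{\delta q}$ maps $\Psi:[0,1]^d\to\T^d$ of class $C^r$, such that the derivatives of orders $1$ to $r$ of $T^j\circ\Psi$, $0\le j\le q$, have norm at most $1$.
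\end{thm}

We also need a case of the quantitative Sard theorem. The semialgebraic facts used in its proof can be found in \cite{YC}.

\begin{lem}\label{lem:sard}
Let $r\ge2$ and $0<\Theta\le1$. Suppose that the derivatives of orders $1$ to $r$ of $\phi:[0,1]^d\to\R^v$ are bounded by $1$. Then
\[
\Leb\,\phi\big(\{\|\wedge^vD\phi\|\le\Theta\}\big)\le C_{d,v,r}\,\Theta^{1-d/(r-1)}.
\]
\end{lem}

\begin{proof}
In this proof constants depend on $d,v,r$. Divide $[0,1]^d$ into $O(\Theta^{-d/(r-1)})$ cubes of side at most $\Theta^{1/(r-1)}$. On each cube, $\phi$ is within $C\Theta$ in $C^1$ of a polynomial map $Q$ of degree less than $r$. Let $\Sigma$ be the part of the cube where $\|\wedge^vDQ\|\le C\Theta$. By semialgebraic choice, $Q(\Sigma)$ is the image of a semialgebraic subset of $\Sigma$ of dimension at most $v$ and of bounded complexity. This subset has bounded $v$-dimensional volume, so the area formula gives $\Leb Q(\Sigma)\le C\Theta$. The boundary of $Q(\Sigma)$ has bounded complexity and diameter, and dimension less than $v$. Hence the $C\Theta$-neighborhood of $Q(\Sigma)$ also has measure $O(\Theta)$. Summing over the cubes proves the lemma.
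\end{proof}

\subsection{Orbits with a short skeleton}
\quad Fix an admissible $k$ and put $\sigma=e^{-3\Lambda m}$.

\begin{lem}\label{lem:code}
Let $h_0\in\Omega$ and $L\ge0$. Consider the pairs $(x,h)$ such that $h\in\Omega$, $\|h-h_0\|_\HH\le\sigma$, $x\in\Fix(f_h^p)$, and $x$ has a skeleton $U$ with $\len U\le L$. These pairs can be divided into at most $e^{L+C\theta p}$ classes, in such a way that any two orbits in one class stay at distance less than $1/p$ at all times.
\end{lem}

\begin{proof}
We attach three sets of data to a pair, and put pairs with the same data in one class.

\emph{The skeleton.} Take a grid of squares of side comparable to $\sigma'=e^{-2\Lambda m}$. Record $U$. For every short block $[i,j]$ that meets $U$, record $\lceil d(i,j)\rceil$ and the square containing $x_i$. On that square, $f_h^{j-i}$ is within $C\sigma'$ of the linearization of $f_{h_0}^{j-i}$ at the center. This linearization preserves area and has norm at most $Ce^{d(i,j)}$. So the square containing $x_j$ has at most $Ce^{d(i,j)}$ possible values. The first square of each interval of $U$ has $Ce^{4\Lambda m}$ possible values. By \eqref{scales}, these data take at most $e^{L+C\theta p}$ values. They determine $x_j$ for $j\in U$ up to $Ce^{-\Lambda m}$.

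\emph{The crowded clusters.} Let $g=\lfloor\log^{3/2}p\rfloor$, and cut $[0,p)$ into consecutive pieces of length $g$, the last one possibly shorter. We claim that if $j$ is in a crowded cluster, then at least $M$ pieces contain a site $j'$ with $|x_{j'}-x_j|\le e^{-3\Lambda g}$.

This is clear if no two sites of the cluster differ by at most $g$. Otherwise two of them differ by some $q\in[1,g]$, and then $|x_{j+q}-x_j|\le Cp\rho e^{\Lambda g}$. Since $\log(1/\rho)/g\to\infty$, all points $x_{j+iq}$ with $0\le iq\le(M+3)g$ are within $e^{-3\Lambda g}$ of $x_j$. This proves the claim.

Select each piece independently with probability $\theta$. If the first site of a piece is crowded and none of its $M$ associated pieces is selected, select that piece too. This happens with probability at most $(1-\theta)^M\le\theta$. So there is a set of at most $2\theta(p/g+1)$ pieces such that, for each crowded first site $j$, the point $x_j$ is within $e^{-3\Lambda g}$ of an orbit point in a selected piece. Record this set, and the first point of each selected piece to precision $e^{-3\Lambda g}$. These data take at most $e^{C\theta p}$ values. They determine the orbit on the selected pieces up to $Ce^{-2\Lambda g}$.

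\emph{Pointers.} For the first site $j$ of every piece, record a site $j'$, in $U$ or in a selected piece, with $|x_{j'}-x_j|\le e^{-3\Lambda g}$. It exists because $U$ is a skeleton. These data take at most $p^{p/g+1}=e^{o(p)}$ values.

Two orbits with the same data are within $Ce^{-2\Lambda g}$ at the start of each piece. Hence they are within $Ce^{-\Lambda g}<1/p$ at all times.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sep}}
\quad We show that, for large $p$ and all integers $0\le\lambda\le\Lambda p+1$,
\begin{equation}\label{mean}
\mathbb E\big[\mathbf 1_\Omega N_p(h,\lambda)\big]\le e^{\lambda+C\theta p}.
\end{equation}
Since $\mu_p\le e^{\Lambda p}$, Markov's inequality and the Borel--Cantelli lemma, applied along a sequence $\theta\to0$, then give the theorem.

There are $e^{o(p)}$ possible triples $(k,V,K)$ in Proposition \ref{pro:main}. It therefore suffices to fix one triple, and to count only the points for which the conclusion of the proposition holds with that triple. Let $N'(h)$ be the largest size of a $p$-separated set of such points, with $N'=0$ outside $\Omega$.

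Let $\phi_1,\dots,\phi_v$ be an orthonormal basis of $V$. We can write $h=h^\perp+\sum\tau_i\phi_i$, where $\tau\in\R^v$ is a standard Gaussian vector independent of $h^\perp$. Fix $h^\perp$. Since $N'\le e^{Cp}$, the event $|\tau|>p$ contributes at most $1$ to the expectation. By \eqref{scales}, the ball $|\tau|\le p$ is covered by $e^{C\theta p}$ cubes of diameter $\sigma$. Fix one of these cubes that contains a parameter $\tau^0$ whose function $h_0$ belongs to $\Omega$.

By Lemma \ref{lem:code}, the relevant pairs $(x,\tau)$ with $\tau$ in this cube fall into at most $e^{K+\lambda+C\theta p}$ classes. For fixed $\tau$, distinct points of a $p$-separated set lie in different classes. The Gaussian density is at most $1$. So \eqref{mean} follows once we show that the projection of each class to $\R^v$ has outer measure at most $e^{-K+C\theta p}$. We may assume $v\ge1$.

Cut off the dependence on $\tau-\tau^0$ outside a small fixed neighborhood of $0$. Then $(x,\tau)\mapsto(f_h(x),\tau)$ extends to a map $T$ of $\T^{2+v}$, belonging to a $C^\infty$-bounded set that does not depend on $p$. Recall that $v$ is bounded in terms of $\theta$. Choose $r$ with
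\[
\frac{2n\Lambda(v+2)}{r-1}\le\theta.
\]
A class lies in a Bowen ball of $T$ of length $np$ and radius $2/p$. By Theorem \ref{thm:yomdin}, it is covered by the images of at most $e^{\theta p}$ maps $\Psi$. Let $\phi$ be the $\tau$-component of one of them.

Suppose that $\Psi(y)$ belongs to the class, and let $e$ be a unit vector. The $x$-components $u_j$ of $D(T^j\circ\Psi)(y)e$ have norm at most $1$. They solve \eqref{var} with $\varphi=D\phi(y)e\in\R^v\cong V$. Thus $\|\mathcal L_i\circ D\phi(y)\|\le1$ for the forms of Proposition \ref{pro:main}(b). Complete these forms to a basis of $V^*$ by an orthonormal family orthogonal to them. Since $\|D\phi\|\le1$, we obtain
\[
\|\wedge^vD\phi(y)\|\le\Theta:=\min(1,e^{-K+C\theta p}).
\]
Here $\Theta\ge e^{-2n\Lambda p}$. By Lemma \ref{lem:sard} and the choice of $r$, the values of $\phi$ at such points $y$ lie in a set of measure at most $\Theta e^{2\theta p}$. Summing over $\Psi$ gives the required bound. \qed

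\section{Nondegeneracy of periodic points}\label{sec:nondeg}

\subsection{A small-ball estimate}

\begin{lem}\label{lem:small}
There are absolute constants $c_1,C_1>0$ with the following property. Let $p$ be large, $1\le q\le p$, $W\ge e^{p^2}$, $0<\delta<1$ and $\tau\in[-2,2]$. The probability that $h\in\Omega$ and some $x$ satisfies
\[
|x_q-x_0|\le\delta,\qquad|\tr Df_h^q(x)-\tau|\le\delta,\qquad\prod_{0<j<q}|x_j-x_0|\ge W^{-1}
\]
is at most $\delta^{c_1}W^{C_1}$.
\end{lem}

\begin{proof}
The exponents $O(1)$ below are absolute, because $W$ absorbs every factor $e^{Cp}$. Let $\Delta(z)=\sin^2\pi z^{(1)}+\sin^2\pi z^{(2)}$ for $z=(z^{(1)},z^{(2)})$. The trigonometric polynomial
\[
\prod_{0<j<q}\Big(\frac{\Delta(z-z_j)}{\Delta(z_0-z_j)}\Big)^2
\]
equals $1$ at $z_0$ and vanishes to order $4$ at $z_1,\dots,z_{q-1}$. Multiplying it by a trigonometric polynomial of bounded degree, we can prescribe any gradient and Hessian of size at most $1$ at $z_0$. The result has degree $O(p)$ and norm $W^{O(1)}$ in $\HH$.

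Write $A=Df_h^q(x)$. A gradient $v$ changes $x_q$ by $AQ_0v$ to first order. A Hessian $S$ with zero gradient leaves the orbit unchanged, and changes $A$ by $AX$, where $X=D\pi_+^{-1}JS\,D\pi_-^{-1}$. The map $S\mapsto X$ is a uniformly invertible map onto the traceless matrices.

Let $\delta<\kappa<1/10$. We distinguish two cases.
\begin{itemize}
\item If $\|A-\frac12(\tr A)I\|\ge\kappa$, put $G=(x_q-x_0,\ \tr A-\tau)$, $\delta_*=\delta$ and $Y=W/\kappa$.
\item Otherwise put $G=(x_q-x_0,\ A_{12})$, $\delta_*=\kappa$ and $Y=W$. Here $|A_{12}|\le\kappa$ and $|A_{11}|\ge1/2$.
\end{itemize}
In both cases $|G|\le2\delta_*$, and some $3\times3$ minor of the derivative of $G$ in the variables $\zeta_k$, $|k|=O(p)$, has modulus at least $Y^{-O(1)}$.

We claim that each case has probability at most $\delta_*Y^{O(1)}$. We may assume that $\delta_*$ is smaller than a large negative power of $Y$. Move $x$ to the nearest point of a grid of mesh $\delta_*$. Then $|G|\le W\delta_*$, and the minor loses at most a factor $2$. Fix the grid point, the three variables, and the values of all other $\zeta_k$. The three variables range in a cube of side $O(p)$, which we divide into cubes of side $Y^{-O(1)}$. If a small cube meets the event, then $G$ is injective on it and has Jacobian at least $Y^{-O(1)}$. The conditional probability is therefore at most $\delta_*^3Y^{O(1)}$. Summing over the $O(\delta_*^{-2})$ grid points and the $O(p^6)$ triples proves the claim.

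The total probability is at most $W^{O(1)}(\delta\kappa^{-O(1)}+\kappa)$. Take for $\kappa$ a small power of $\delta$. If this power is not below $1/10$, the asserted bound is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nondeg}}
\quad Let $\delta\to0$ in Lemma \ref{lem:small}, for countably many $W$ and for all $\tau\in2\cos(2\pi\mathbb Q)$. We find that almost surely no periodic point has a root of unity as a multiplier. So all fixed points of all iterates are isolated, and each $\Fix(f_h^p)$ is finite.

Choose an integer $\alpha\ge3$ so large that $\varepsilon=2\sum_{i\ge2}i^{1-\alpha}$ satisfies $C_1\varepsilon\le c_1/6$. Put $\delta_q=\exp(-p^3q^\alpha)$. Suppose that $x$ has minimal period $p$ and $|\det(Df_h^p(x)-I)|<\delta_p$. Let $q$ be the smallest divisor of $p$ with $|x_q-x_0|\le\delta_q$.

Let $0<j<q$ and $g=\gcd(j,q)$. Modulo $p$, the number $g$ is a combination of $j$ and $q$ with coefficients in $[0,p)$. Hence
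\[
\delta_g<|x_g-x_0|\le pe^{\Lambda p}\big(|x_j-x_0|+\delta_q\big),
\]
which gives $|x_j-x_0|\ge\delta_g^2$. At most $i$ values of $j$ have $g=q/i$. Therefore
\[
\prod_{0<j<q}|x_j-x_0|\ge\delta_q^{\,\varepsilon}.
\]

If $q<p$, then $x_0$ and $x_q$ are distinct fixed points of $f_h^p$ at distance at most $\delta_q$. Taylor's formula gives
\[
|2-\tr Df_h^p(x)|=|\det(Df_h^p(x)-I)|\le e^{Cp}\delta_q.
\]
For $q=p$ this holds by assumption. With $A=Df_h^q(x)$, we also have $\|Df_h^p(x)-A^{p/q}\|\le e^{Cp}\delta_q$. If $\nu$ is an eigenvalue of $A$ with $|\nu|\le1$, then
\[
|1-\nu^{p/q}|^2\le|2-\tr A^{p/q}|\le e^{Cp}\delta_q.
\]
So $\tr A$ is within $\delta_q^{1/3}$ of $2\cos(2\pi i/p)$ for some integer $i$.

Apply Lemma \ref{lem:small} with $\delta=\delta_q^{1/3}$ and $W=\delta_q^{-\varepsilon}$, and sum over $q$ and $i$. The probability that such an $x$ exists is at most $p^2\exp(-c_1p^3/6)$. The Borel--Cantelli lemma completes the proof. \qed

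\section{The sum rule}\label{sec:sum}

\subsection{Proof of Theorem \ref{thm:sum}}
\quad Fix $h\in\Omega$ satisfying the conclusions of Theorems \ref{thm:sep} and \ref{thm:nondeg}, and write $f=f_h$. Let $b=\lceil\sqrt p\,\rceil$ and $r_0=e^{-C_2b}$, where $C_2$ is a large constant.

\begin{lem}\label{lem:bezout}
For every $x\in\Fix(f^p)$, at most $e^{o(p)}$ points $y$ of minimal period $p$ satisfy $|f^jy-f^jx|\le r_0/8$ for all $j$. The bound is uniform in $x$.
\end{lem}

\begin{proof}
Let $\tilde h$ be the truncation of $h$ to the frequencies $|k|\le e^b$. Since $\beta\ge2\alpha+11$,
\[
\|h-\tilde h\|_{C^3}\le\exp(-b^\beta/2)\le\exp(-p^{\alpha+5}).
\]
In a complex strip of width $ce^{-b}$, with $c$ small, the derivatives of $\tilde h$ up to order $3$ are bounded independently of $p$, and $\|D^2\tilde h\|\le1$. Since $F$ is analytic, $f_{\tilde h}$ extends holomorphically to a strip of comparable width, with a bounded Lipschitz constant. So, for $C_2$ large, the iterates $f_{\tilde h}^j$ with $j\le b$ are holomorphic, with oscillation at most $1$, on the complex ball of radius $r_0$ about any real point. Their Taylor polynomials of degree $p^{\alpha+6}$ therefore approximate $f^j$ in $C^1$, on the real ball of radius $r_0/4$, within $\exp(-p^{\alpha+4})$.

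Cut the period into $N=\lceil p/b\rceil$ intervals of lengths $b_i\le b$. In local coordinates along the orbit of $x$, each point $y$ gives a solution of the cyclic system
\[
y_{i+1}=f^{b_i}(y_i),\qquad i\in\Z/N\Z.
\]
The Jacobian determinant of this system is $\pm\det(Df^p(y)-I)$, and its first and second derivatives are at most $e^{\Lambda b}$. By Theorem \ref{thm:nondeg} and Cramer's rule, the inverse of the Jacobian matrix has norm at most $\exp(2p^{\alpha+3})$.

By the inverse function theorem, the balls of radius $\exp(-3p^{\alpha+3})$ about distinct solutions are disjoint. Each of them contains a nondegenerate zero of the system obtained by replacing the maps $f^{b_i}$ with the Taylor polynomials above. B\'ezout's theorem bounds the number of such zeros by $p^{2N(\alpha+6)}=e^{o(p)}$.
\end{proof}

Fix $\theta>0$. The points of minimal period $p$ with $\mu_p\le e^\lambda$ are covered by $N_p(h,\lambda)$ Bowen balls of length $p$ and radius $1/p$. By Theorem \ref{thm:yomdin} with $r=1$, each of these balls is covered by $Ce^{\theta p}r_0^{-2}$ sets whose iterates up to time $p$ have diameter at most $r_0/8$. Theorem \ref{thm:sep} and Lemma \ref{lem:bezout} now show that, for large $p$ and all $\lambda\ge0$,
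\[
\#\{x\text{ of minimal period }p:\mu_p(x)\le e^\lambda\}\le e^{\lambda+3\theta p}.
\]
Let $S_p$ be the sum of $1/\mu_p(x)$ over the points of minimal period $p$. Grouping them by the value of $\lceil\log\mu_p(x)\rceil\le\Lambda p+1$ gives $S_p\le e^{4\theta p}$ for large $p$. Every $S_q$ is finite, and a point of minimal period $q\mid p$ has $\mu_p\ge\mu_q$. Hence
\[
\sum_{x\in\Fix(f^p)}\frac1{\mu_p(x)}\le\sum_{q\mid p}S_q\le e^{5\theta p}
\]
for large $p$. Since $\theta$ is arbitrary, the theorem follows. \qed

\subsection{Elliptic points and entropy: Proof of Corollaries \ref{cor:elliptic} and \ref{cor:bowen}}
\quad Each point with $\mu_p(x)\le e^{\chi p}$ contributes at least $e^{-\chi p}$ to the sum in Theorem \ref{thm:sum}. This proves Corollary \ref{cor:elliptic}.

Burguet \cite{Bu} proved the following. If $f$ is a $C^\infty$ diffeomorphism of a compact surface and $0<\chi<h_{\rm top}(f)$, then the number of saddles in $\Fix(f^p)$ whose Lyapunov exponents are $\chi$-away from zero has upper exponential growth rate exactly $h_{\rm top}(f)$. For $f=f_h$, all remaining points of $\Fix(f^p)$ satisfy $\mu_p\le e^{\chi p}$. By Corollary \ref{cor:elliptic} there are at most $e^{\chi p+o(p)}$ of them, and Corollary \ref{cor:bowen} follows. \qed

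\end{document}
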